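\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{On recognisable properties of clusters\\ in three or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\geq 3$. A cluster of a $d$-dimensional binary picture is a connected
component of its $1$'s. Reinhardt proved that a tiling system can check that a
planar picture has a single cluster. We show that this is impossible in
dimension $d$, and we give two characterisations. First, the only recognisable
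conditions on the number of clusters of a nonblank picture are lower bounds.
Second, the shift in which every finite cluster has its size in a set $S$ is
sofic if and only if $S$ is, up to finitely many elements, a nonempty finite
union of sets $m\N$ with $m\geq1$. In particular, the odd shift is not sofic. We
also show that recurrent sandpiles and spanning forests do not form sofic
shifts.
\end{abstract}

\section{Introduction}

A tiling system accepts a picture by guessing a label for each cell and checking
that neighbouring labels are compatible. The resulting \emph{recognisable}
picture languages were introduced in \cite{GR92}. They play the role of regular
languages in higher dimension, and are characterised by existential monadic
second-order logic \cite{GRST96}. Their counterparts on the infinite grid $\Z^d$
are the \emph{sofic shifts}.

Connectivity is a classical test of the power of local checks. It cannot be
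expressed in existential monadic logic on graphs \cite{Fag75}, even on ordered
graphs \cite{Sch96}. In a picture, however, the blank cells may carry labels too,
and Reinhardt obtained the following.

\begin{thm}[\cite{Rei98}]
The language of the two-dimensional binary pictures whose $1$'s are connected is
recognisable.
\end{thm}

His proof depends on planarity, and leaves open the case of dimension three. In
that dimension, a negative answer is known for the weaker model of a finite
automaton walking in the picture \cite{Nak92}. We give a negative answer for
tiling systems. It is the case $T=\{1\}$ of our first characterisation.

\begin{thm}\label{t.number}
Let $d\geq3$ and let $T$ be a set of positive integers. The language of the
$d$-dimensional binary pictures whose number of clusters belongs to $T$ is
recognisable if and only if $t\in T$ implies $t+1\in T$.
\end{thm}

A related problem arises in symbolic dynamics. For a set $S$ of positive
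integers, let $X_S$ be the set of the binary configurations of $\Z^d$ in which
the size of every finite cluster belongs to $S$. Infinite clusters are allowed.
The \emph{even shift}, where $S$ consists of the even numbers, is sofic in every
dimension. The \emph{odd shift} is sofic in dimension two, by an unpublished
argument usually attributed to Cassaigne and to Hochman. To our knowledge, its
status in higher dimension was open. We settle the question for every $S$.

\begin{thm}\label{t.size}
Let $d\geq3$. The shift $X_S$ is sofic if and only if there is a nonempty finite
set $M$ of positive integers such that $S$ and $\bigcup_{m\in M}m\N$ differ by a
finite set.
\end{thm}

Thus the odd shift is not sofic when $d\geq3$. Neither is the shift
$X_\emptyset$, in which all clusters are infinite.

Both theorems come from one rewiring statement
(Proposition~\ref{p.rewire}). Given a tiling system, we build a bundle of wires
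such that, however the system labels it, many of the wires can be exchanged
according to any even permutation, while all the other connections are kept.

Several ingredients have precedents. Comparing the number of permutations of
wires with the number of labellings of a boundary is an argument of Kari and
Moore \cite{KM01}. The use of a group generated by interchangeable permutations
goes back to Schwentick \cite{Sch96}. Raz and Spieker \cite{RS95} proved that
certifying that two matchings form a single cycle takes superlinear
communication; their bound offers another route to our statements that merely
forbid a detached cycle. The two characterisations need exact control of the
number and sizes of the clusters after rewiring. We obtain it from Ramsey's
theorem, and the proofs use none of the results above.

\medskip

In Section~\ref{s.other}, we consider two shifts from statistical mechanics. The
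recurrent configurations of the abelian sandpile \cite{Dha90} form a symbolic
cover of equal entropy of an algebraic $\Z^d$-action \cite{SV09}, and the
soficity of covers of this kind was investigated in \cite{ES97}. We show that
this cover is not sofic when $d\geq3$ (Proposition~\ref{p.sand}). Then we treat
spanning forests, and deduce that the uniform spanning forest of $\Z^d$ is not a
hidden Markov field (Corollary~\ref{c.usf}).

\section{Preliminaries}

Throughout the article, $d\geq3$ is fixed and all alphabets are finite. We write
$[n]=\{1,\dots,n\}$. The symmetric and alternating groups of a set $H$ are
denoted by $\Sym(H)$ and $\Alt(H)$. A permutation of a subset is extended by the
identity.

\subsection{Configurations, pictures}

The elements of $\Z^d$ are called \emph{cells}. Two cells are \emph{neighbours}
if they differ by a unit coordinate vector; this defines the \emph{grid graph}.
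A \emph{box} is a product of $d$ nonempty finite intervals. A
\emph{configuration} over $A$ is a map $\Z^d\to A$, and a \emph{picture} is a
map from a box to $A$. In both cases, a \emph{cluster} is a connected component
of the set of the cells that carry the letter $1$. Its \emph{size} is its number
of cells.

A \emph{shift of finite type} is a set of configurations defined by forbidding
all translates of finitely many finite patterns. A \emph{sofic shift} is the
image of a shift of finite type under a letter-to-letter map.

A \emph{tiling system} consists of an alphabet $B$, a map $\lambda:B\to A$, and a
set of allowed $2\times\dots\times2$ patterns over $B\cup\{\#\}$, where $\#$ is a
new letter. We assume that the pattern made only of $\#$'s is allowed. A picture
is accepted if it is the image under $\lambda$ of a picture which, once extended
by $\#$ to all of $\Z^d$, contains only allowed patterns. The language of the
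accepted pictures is called \emph{recognisable}. Hence, for each recognisable
language there is a sofic shift over $A\cup\{\#\}$ that contains the extension
of a picture if and only if this picture is in the language.

\subsection{Markov sets}

We use only one property of shifts of finite type, a variant of the definition
of topological Markov fields \cite{CHMMP14}. Given an integer $D\geq1$ and a box
$Q$, let $\partial Q$ denote the set of the cells outside $Q$ whose distance to
$Q$, in the maximum norm, is at most $D$.

\begin{defi}
A set $Y\subseteq B^{\Z^d}$ is \emph{Markov}, with range $D$, if the following
holds for every box $Q$. Whenever $y,y'\in Y$ agree on $\partial Q$, the
configuration equal to $y'$ on $Q$ and to $y$ elsewhere belongs to $Y$. A
\emph{Markov image} is the image of a Markov set under a letter-to-letter map.
\end{defi}

A shift of finite type is Markov as soon as $D$ bounds the diameters of its
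forbidden patterns. Hence every sofic shift is a Markov image. The range of a
Markov set may be increased at will, so the product and the intersection of two
Markov sets are Markov.

\subsection{Drawings}

The \emph{drawing} of a subgraph $\Gamma$ of the grid graph is the set of cells
\[
  \{2v \mid v\text{ is a vertex of }\Gamma\}\ \cup\
  \{u+v \mid uv\text{ is an edge of }\Gamma\}.
\]
We identify it with its characteristic function. Cells of the first kind have no
odd coordinate, and those of the second kind have exactly one. Two cells of the
drawing are therefore neighbours only when they come from a vertex and an
incident edge. In other words, the drawing induces the subdivision of $\Gamma$.
In particular, its clusters correspond to the components of $\Gamma$.

\section{Rewiring in a Markov image}\label{s.rewire}

In this section, we fix a Markov set $Y\subseteq B^{\Z^d}$ with range $D$, and
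its image $X=\lambda(Y)$ over an alphabet that contains $0$ and $1$. We proceed
in two steps. A \emph{crossbar} can always be rewired, but in a way that we do
not control. A \emph{switch}, made of many crossbars, can be rewired in a
controlled way.

\subsection{Crossbars}

We write the vertices of the grid as triples in $\Z\times\Z^{d-2}\times\Z$, and
call the last coordinate the \emph{height}. Let
$\mathbf e=(1,0,\dots,0)\in\Z^{d-2}$, and let $L\geq2$ be an integer to be fixed
below.

For each $k\in[L]^{d-2}$, a crossbar has a \emph{row} made of the \emph{inputs}
$(2i,2k,0)$ and the \emph{outputs} $(2L+2j,2k,0)$, where $i,j\in[L]$. Inputs and
outputs are called \emph{ports}. There are $n=L^{d-1}$ ports of each kind. In row
$k$, the \emph{wire} from input $i$ to output $j$ is the path that goes straight
from each of the following vertices to the next:
\begin{gather*}
 (2i,2k,0),\quad (2i,2k,-i),\quad (2i,2k+\mathbf e,-i),\\
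 (2L+2j,2k+\mathbf e,-i),\quad (2L+2j,2k,-i),\quad (2L+2j,2k,0).
\end{gather*}
Its number of edges is
\begin{equation}\label{e.length}
  i+1+(2L+2j-2i)+1+i=2L+2j+2,
\end{equation}
which depends on its output only.

A \emph{setting} of the crossbar chooses a bijection from inputs to outputs in
each row. The corresponding wires are pairwise vertex-disjoint. Indeed, different
rows use different middle coordinates. Within row $k$, the vertical parts have
middle coordinate $2k$ and distinct first coordinates, whereas the remaining
vertices have middle coordinate $2k+\mathbf e$ and a height that determines the
wire.

The drawing of every setting lies in the cube
$Q=[0,8L]^{d-1}\times[-8L,0]$. There are $(L!)^{L^{d-2}}$ settings, and
$|\partial Q|=O(L^{d-1})$. Since $\log L!\sim L\log L$, we may fix $L$ such that
\begin{equation}\label{e.count}
  (L!)^{L^{d-2}}>|B|^{|\partial Q|}.
\end{equation}

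We place copies of the crossbar by translating it along the first axis by
multiples of $2(4L+D)$. Their cubes are translated twice as far. All ports have
even coordinates, and if $Q,Q'$ are the cubes of two different crossbars, then
$Q'$ is disjoint from $Q\cup\partial Q$.

\begin{lem}\label{l.default}
Each crossbar has a setting, called its \emph{default}, with the following
property. If $y\in Y$ and $\lambda(y)$ shows the default on the cube $Q$ of the
crossbar, then there is $y'\in Y$, equal to $y$ outside $Q$, such that
$\lambda(y')$ shows another setting on $Q$.
\end{lem}

\begin{proof}
Say that $\beta\in B^{\partial Q}$ \emph{allows} a setting if there is $z\in Y$
that restricts to $\beta$ and such that $\lambda(z)$ coincides on $Q$ with the
drawing of this setting. At most $|B|^{|\partial Q|}$ settings are the only
setting allowed by some $\beta$. By~\eqref{e.count}, we may take as default a
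setting that is not one of them.

If $y$ is as in the statement, its restriction to $\partial Q$ allows the
default, hence also another setting, witnessed by some $z\in Y$. Replacing $y$ by
$z$ on $Q$ gives $y'$.
\end{proof}

From now on, we number the inputs and the outputs of each crossbar from $1$ to
$n$, in such a way that the default joins input $s$ to output $s$. Every other
setting is then a nontrivial permutation of $[n]$.

\subsection{Nets}\label{s.nets}

Consider finitely many crossbars, and a partition of their ports into classes,
which we call \emph{nets}. We connect the ports of each net as follows.

Let $R=\Z^{d-1}\setminus(2\Z)^{d-1}$. This set is the union of the hyperplanes on
which some coordinate takes a given odd value. Since $d-1\geq2$, it is connected.
Moreover, every point of $(2\Z)^{d-1}$ has a neighbour in $R$.

We give the nets distinct positive heights. For the net of height $\ell$, we draw
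a vertical segment from each of its ports up to height $\ell$. We then join the
upper ends by a finite tree in which they are leaves, and whose other vertices
form a nonempty subset of $R\times\{\ell\}$. If the net has one or two ports, we
take this tree to be a path.

No vertical segment meets $R\times\Z$, so the subgraphs of different nets are
vertex-disjoint. They meet the wires only at the ports.

\subsection{Switches}

Let $h\geq3$. By Ramsey's theorem, there is an integer $N$ such that, for every
colouring of the $n$-subsets of $[N]$ with $(n!)^2$ colours, some set of $h+2n-2$
elements has all its $n$-subsets of the same colour.

A \emph{scheme} is a map $\kappa$ that gives each $n$-subset $E$ of $[N]$ a
nontrivial permutation of $[n]$. We let $\kappa(E)$ act on $E$ through the
increasing bijection $[n]\to E$. Let $G(\kappa)$ be the subgroup of $\Sym([N])$
generated by these permutations.

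\begin{lem}\label{l.ramsey}
For any two schemes $\kappa$ and $\kappa'$, there is a set $H\subseteq[N]$ of $h$
elements such that $\Alt(H)\subseteq G(\kappa)\cap G(\kappa')$.
\end{lem}

\begin{proof}
Let $W$ be a set of $h+2n-2$ elements on whose $n$-subsets both schemes are
constant. Let $H$ consist of the $h$ middle elements of $W$. By symmetry, it is
enough to treat $\kappa$.

Let $\tau$ be the constant value of $\kappa$, and choose $s$ with
$\tau(s)\neq s$. Let $F$ consist of $s-1$ elements of $W$ below $H$ and $n-s$
elements of $W$ above $H$. Each $a\in H$ is the $s$-th element of $F\cup\{a\}$.
Let $\tau_a\in G(\kappa)$ be the generator attached to this set. It fixes
$H\setminus\{a\}$ pointwise, and maps $a$ to an element $c\in F$ that does not
depend on $a$.

For distinct $a,b\in H$, we have $\tau_b=(a\ b)\,\tau_a\,(a\ b)$. Hence
\[
  \tau_b\tau_a^{-1}=(a\ b)\,\tau_a(a\ b)\tau_a^{-1}=(a\ b)(c\ b),
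\]
which is a $3$-cycle on $\{a,b,c\}$. These $3$-cycles generate
$\Alt(H\cup\{c\})$.
\end{proof}

Let $E_1,\dots,E_q$ be a sequence made of $N!\cdot(n!)^{\binom Nn}$ consecutive
\emph{rounds}, each of which lists all the $n$-subsets of $[N]$ once.

\begin{defi}
A \emph{switch} consists of $q$ crossbars and has $N$ \emph{tracks}, numbered by
$[N]$. Input $s$ and output $s$ of the $t$-th crossbar belong to the track whose
number is the $s$-th element of $E_t$. Along each track, the output of each
crossbar and the input of the next one form an \emph{inner net}. The first input
and the last output of track $i$ are called \emph{input $i$} and \emph{output
$i$} of the switch. These $2N$ ports are its \emph{terminals}.
\end{defi}

View the setting of the $t$-th crossbar as a permutation $\tau_t$ of $E_t$. The
wires and inner nets then form $N$ disjoint paths, which join input $i$ of the
switch to output $\sigma(i)$, where $\sigma=\tau_q\circ\dots\circ\tau_1$. We say
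that the switch \emph{realises} $\sigma$. With the default settings, it realises
the identity.

\subsection{Circuits}

A \emph{circuit} consists of finitely many switches, using distinct crossbars,
and of a partition of their terminals into \emph{outer nets}. All nets are drawn
as in Section~\ref{s.nets}.

Given the settings, the \emph{junction graph} has the outer nets as vertices. For
each switch, realising $\sigma$ say, and each $i\in[N]$, it has an edge from the
net of input $i$ to the net of output $\sigma(i)$. The clusters of the drawing of
the circuit correspond to the components of the junction graph.

\begin{prop}\label{p.rewire}
Consider a circuit, and a configuration $x\in X$ that shows the default on the
cube of each of its crossbars. One can attach to each switch $\Sigma$ a group
$G_\Sigma\subseteq\Sym([N])$ so that the following hold.
\begin{enumerate}
\item[(a)] For every choice of elements $\sigma_\Sigma\in G_\Sigma$, some
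configuration of $X$ differs from $x$ only by the settings of the crossbars, and
makes each switch $\Sigma$ realise $\sigma_\Sigma$.
\item[(b)] For any switches $\Sigma$ and $\Sigma'$, equal or not, there is a set
$H$ of $h$ tracks such that $\Alt(H)\subseteq G_\Sigma\cap G_{\Sigma'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $x=\lambda(y)$ with $y\in Y$. For each crossbar, fix one modification of
$y$ on its cube, as given by Lemma~\ref{l.default}. Modifying one cube leaves $y$
unchanged on $\partial Q$ for every other cube $Q$. Applying the Markov property
repeatedly, we may thus perform any subset of these modifications and stay in
$Y$.

Let $\Sigma$ be a switch. In each of its rounds, the modified settings form a
scheme. There are at most $(n!)^{\binom Nn}$ schemes, so some scheme $\kappa$
occurs in at least $N!$ rounds. We set $G_\Sigma=G(\kappa)$. Item (b) follows
from Lemma~\ref{l.ramsey}.

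Since $G_\Sigma$ is finite, each of its elements is a product of fewer than $N!$
generators, without inverses. We take the successive factors from successive
rounds with scheme $\kappa$, modifying one crossbar in each, and leave all other
crossbars of $\Sigma$ at their default. Doing so in every switch gives item (a).
\end{proof}

The next lemma lets us prescribe the sizes of the clusters.

\begin{lem}\label{l.cost}
For every circuit, there is an integer $e_0\geq1$ with the following property.
Give each outer net a \emph{cost} in $\{e_0,e_0+1,\dots\}\cup\{\infty\}$. Then
one can add cells of positive height to the drawing so that, for all settings,
the clusters still correspond to the components of the junction graph, and the
size of each cluster is the sum of the costs of its outer nets.
\end{lem}

\begin{proof}
Let the \emph{weight} of a net be the number of its cells of positive height,
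plus the number of cells of the wires that end at its outputs, ports included.
By~\eqref{e.length}, the weight does not depend on the settings. The size of a
cluster is the sum of the weights of its inner and outer nets.

The weight of a net may be raised by any finite or infinite amount. Indeed, let
$\ell$ be its height. Since $R$ is infinite and connected, there is a ray in
$R\times\{\ell\}$ that starts on the tree of the net and does not meet it again.
This ray meets no other net, and we add an initial segment of its drawing.

Let $w$ be larger than the weights of all inner nets. If an inner net goes from
the $t$-th to the $t'$-th crossbar of a switch, we raise its weight to $(t'-t)w$.
For a terminal $p$, let $t(p)$ be the index of its crossbar within its switch.
Whatever the settings, the inner nets on the path from an input terminal $p$ to
an output terminal $p'$ have total weight $(t(p')-t(p))w$. Hence the size of a
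cluster is the sum, over its outer nets $\nu$, of
\[
  \operatorname{weight}(\nu)
  +w\sum_{\text{outputs }p'\in\nu}t(p')
  -w\sum_{\text{inputs }p\in\nu}t(p).
\]
By raising the weight of $\nu$, we can give this quantity any sufficiently large
value.
\end{proof}

Most of our circuits are built from the following one.

\begin{defi}
A \emph{coil} is a switch with outer nets $\nu_0,\dots,\nu_N$, where input $i$
belongs to $\nu_{i-1}$ and output $i$ belongs to $\nu_i$. For tracks $a<b<c$, we
let $\sigma_{abc}$ denote the $3$-cycle $a\mapsto c$, $c\mapsto b$, $b\mapsto a$.
\end{defi}

\begin{lem}\label{l.coil}
If a coil realises the identity, its junction graph is the path
$\nu_0,\dots,\nu_N$. If it realises $\sigma_{abc}$, its junction graph has three
components: the path $\nu_0,\dots,\nu_{a-1},\nu_c,\dots,\nu_N$, a cycle through
$\nu_a,\dots,\nu_{b-1}$, and a cycle through $\nu_b,\dots,\nu_{c-1}$.
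\end{lem}

\begin{proof}
The edges go from $\nu_{i-1}$ to $\nu_{\sigma(i)}$. For $\sigma=\sigma_{abc}$,
those that differ from the default are $\nu_{a-1}\nu_c$, $\nu_{b-1}\nu_a$ and
$\nu_{c-1}\nu_b$.
\end{proof}

The nets of a coil have at most two ports, and are drawn as paths. So, when no
cells are added, the drawing itself induces a path in the first case of
Lemma~\ref{l.coil}, and a path and two cycles in the second.

\section{Characterisation of the recognisable conditions}

\subsection{The number of clusters}

\begin{proof}[Proof of Theorem~\ref{t.number}]
\emph{Forward direction.} Let $X$ be the sofic shift over $\{0,1,\#\}$ associated
with the language, and let $t\in T$. We apply Section~\ref{s.rewire} with $h=4$.

Consider the circuit made of two coils that share the same outer nets
$\nu_0,\dots,\nu_N$. With the default settings, its drawing has one cluster. We
add $t-1$ isolated cells far from the circuit, and take a box that contains all
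these cells and all the cubes. The resulting picture has $t$ clusters, so its
extension by $\#$ belongs to $X$.

By Proposition~\ref{p.rewire}, there are tracks $a<b<c<f$ and an accepted picture
in which the first coil realises $\sigma_{abc}$ and the second realises
$\sigma_{bcf}$. We apply Lemma~\ref{l.coil} to each of them. The nets
$\nu_b,\dots,\nu_{c-1}$ form a component for both coils. The second coil connects
every $\nu_i$ with $i<b$ to $\nu_0$, and the first connects every $\nu_i$ with
$i\geq c$ to $\nu_0$. The junction graph thus has exactly two components, and the
picture has $t+1$ clusters. Hence $t+1\in T$.

\smallskip
\emph{Backward direction.} The empty language is recognisable, so let
$T=\{t,t+1,\dots\}$. A picture has at least $t$ clusters if and only if its $1$'s
can be coloured by $[t]$ so that neighbouring $1$'s have the same colour and
every colour occurs. The first condition is local. To check that colour $i$
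occurs, we guess a set of marked cells that contains the corner with the least
coordinates. We require that every marked cell either has colour $i$, or has a
marked neighbour in some positive coordinate direction. These conditions are
local and, since the picture is finite, they can be met exactly when colour $i$
occurs.
\end{proof}

\subsection{The sizes of clusters}

The two directions of Theorem~\ref{t.size} are Propositions~\ref{p.nec}
and~\ref{p.suf}.

\begin{prop}\label{p.nec}
If $X_S$ is a Markov image, then there is a nonempty finite set $M$ of positive
integers such that $S$ and $\bigcup_{m\in M}m\N$ differ by a finite set.
\end{prop}

\begin{proof}
We apply Section~\ref{s.rewire} to $X=X_S$, with three different circuits. Each
time, the costs are implemented by Lemma~\ref{l.cost}, and all other cells carry
the letter $0$.

\begin{claim}\label{c.inf}
The set $S$ is infinite.
\end{claim}

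\noindent\emph{Proof of the claim.}
Take $h=3$ and one coil. Give $\nu_0$ the cost $\infty$, and all other outer nets
a finite cost $e\geq e_0$. The default configuration has a single cluster, which
is infinite, so it belongs to $X_S$. By Proposition~\ref{p.rewire} and
Lemma~\ref{l.coil}, some configuration of $X_S$ has a cluster of size $(b-a)e$,
with $b>a$. The claim follows since $e$ is arbitrarily large.

\begin{claim}\label{c.down}
There are positive integers $P$ and $r_0$ such that $r\in S$ and $r\geq r_0$
imply $r-P\in S$.
\end{claim}

\noindent\emph{Proof of the claim.}
Take $h=3$ and $K=N\cdot N!$ coils arranged in a ring: the net $\nu_N$ of each
coil is the net $\nu_0$ of the next one. There are $KN$ outer nets. Let $e_0$ be
the bound of Lemma~\ref{l.cost} for this circuit, and set $r_0=KNe_0$ and
$P=N!\,e_0$.

Let $r\in S$ with $r\geq r_0$. Give every outer net the cost $e_0$, except for one
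net shared by two coils, which gets the cost $e_0+r-r_0$. The default
configuration has a single cluster, of size $r$, so it belongs to $X_S$.

By Proposition~\ref{p.rewire}, each coil may realise, independently of the
others, either the identity or some $\sigma_{abc}$. In the latter case, it
detaches from the ring $c-a$ nets, all of cost $e_0$. The number $c-a$ takes fewer
than $N$ values, all between $2$ and $N-1$. So one value $j$ is shared by at least
$N!$ coils. We rewire exactly $N!/j$ of these coils. What remains of the ring is a
cluster of size $r-P$, in a configuration of $X_S$.

\begin{claim}\label{c.mult}
For each $k\geq1$, every sufficiently large $r\in S$ satisfies $kr\in S$.
\end{claim}

\noindent\emph{Proof of the claim.}
Take $h=k+2$ and one switch. For each $i$, let input $i$ and output $i$ form an
outer net. Give all these nets the cost $r$, where $r\in S$ and $r\geq e_0$. The
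default configuration has $N$ clusters of size $r$, so it belongs to $X_S$.

Let $H$ be given by Proposition~\ref{p.rewire}. Some even permutation of $H$ has
a cycle of length $k$: take a $k$-cycle and, if $k$ is even, multiply it by a
disjoint transposition. Realising this permutation creates a cluster of size
$kr$.

\medskip
Let $U\subseteq\Z/P\Z$ be the set of the residue classes that contain infinitely
many elements of $S$. It is nonempty by Claim~\ref{c.inf}. By Claim~\ref{c.down},
every integer $r\geq r_0$ whose class is in $U$ belongs to $S$. Hence $S$ differs
by a finite set from the set of the positive integers whose class is in $U$.

By Claim~\ref{c.mult}, the set $U$ is closed under multiplication by every
positive integer. It is therefore a union of subgroups of $\Z/P\Z$. Each of them
is of the form $m\Z/P\Z$, and these integers $m$ make up $M$.
\end{proof}

The converse extends the usual flow argument for the even shift.

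\begin{prop}\label{p.suf}
Let $M$ be a nonempty finite set of positive integers. If $S$ and
$\bigcup_{m\in M}m\N$ differ by a finite set, then $X_S$ is sofic.
\end{prop}

\begin{proof}
Choose $r_1$ such that the two sets agree above $r_1$. Call a cluster
\emph{small} if its size is at most $r_1$, and \emph{large} otherwise. The cells
within distance $r_1$ of a given $1$ determine whether its cluster is small and,
if so, its size. Hence the condition on small clusters is local.

On the cells of large clusters, we guess an element $m\in M$, and require it to
be equal on neighbours. We also guess a \emph{flow}: elements
$\phi(u,v)=-\phi(v,u)$ of $\Z/m\Z$, for neighbours $u,v$ in the cluster, such that
\begin{equation}\label{e.flow}
  \sum_v\phi(u,v)=1\qquad\text{for every cell $u$ of the cluster.}
\end{equation}
All these conditions define a shift of finite type.

If a finite cluster has a flow, summing~\eqref{e.flow} shows that $m$ divides its
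size. Conversely, if $m$ divides its size, sending one unit from every cell along
a path to a fixed root gives a flow.

An infinite cluster has a flow for every $m$. Indeed, one
satisfies~\eqref{e.flow} on a finite set $F$ of cells by sending one unit from
each of them to a cell outside $F$, and compactness gives a flow on the whole
cluster. Since $M$ is nonempty, the image of our shift of finite type is exactly
$X_S$.
\end{proof}

\section{Other notable shifts that are not sofic}\label{s.other}

\subsection{Recurrent sandpiles}

Let $\gamma\geq2d$ be an integer. A configuration $x$ over
$\{0,\dots,\gamma-1\}$ is \emph{recurrent} if every nonempty finite set $F$ of
cells contains a cell $v$ that has at most $x(v)$ neighbours in $F$
\cite{Dha90,SV09}. The case $\gamma=2d$ is the critical sandpile, and the others
are the dissipative ones.

\begin{prop}\label{p.sand}
The set of the recurrent configurations is not a Markov image. In particular, it
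is not sofic.
\end{prop}

\begin{proof}
Assume the contrary. We apply Section~\ref{s.rewire} with $h=3$, the letter
$2d-1$ playing the role of the blank letter $0$. Let $x$ be equal to $1$ on the
drawing of a coil with the default settings, and blank elsewhere.

First, every blank cell is the start of an infinite path of blank cells. If the
cell has two odd coordinates, move along a third direction. If it has exactly one
odd coordinate, it has a neighbour with two. If it has none, it is $2v$ for a
vertex $v$ outside the circuit, so all its neighbours are blank.

Let $F$ be a nonempty finite set of cells. If $F$ contains a blank cell, then it
contains a blank cell with a neighbour outside $F$, hence with at most $2d-1$
neighbours in $F$. Otherwise, $F$ lies in the drawing, which induces a path, so
some cell of $F$ has at most one neighbour in $F$. Thus $x$ is recurrent.

By Proposition~\ref{p.rewire} and Lemma~\ref{l.coil}, some recurrent
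configuration contains a cycle of cells with value $1$. Each of these cells has
two neighbours in the cycle, a contradiction.
\end{proof}

\subsection{Spanning forests}

A set of edges of the grid is coded by a configuration, in which each cell
records its edges in the $d$ positive directions. A \emph{forest} is a set of
edges without a cycle.

\begin{prop}\label{p.forest}
Let $X$ be a set of forests such that every finite path of the grid is contained
in some member of $X$. Then $X$ is not a Markov image.
\end{prop}

\begin{proof}
Assume that $X=\lambda(Y)$ with $Y$ Markov. Consider the pairs
$(y,x')\in Y\times\{0,1\}^{\Z^d}$ such that every edge between two $1$'s of $x'$
belongs to $\lambda(y)$. This condition is local, so these pairs form a Markov
set. Their second components form a Markov image $X'$.

We apply Section~\ref{s.rewire} to $X'$, with $h=3$. The drawing of a coil with
the default settings induces a finite path, so it belongs to $X'$. By
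Proposition~\ref{p.rewire} and Lemma~\ref{l.coil}, some member of $X'$ contains a
cycle of $1$'s. Hence some member of $X$ contains a cycle, a contradiction.
\end{proof}

Every finite path extends to a spanning tree of the grid. Hence neither the shift
of all forests, nor the shift of the spanning forests whose components are all
infinite, is sofic.

A probability measure on $B^{\Z^d}$ is a \emph{Markov field} if, for some range
$D$ and every box $Q$, the labels inside $Q$ and those outside $Q\cup\partial Q$
are independent given the labels on $\partial Q$. A \emph{hidden Markov field} is
the image of a Markov field under a letter-to-letter map. The \emph{uniform
spanning forest} is the weak limit of the uniform spanning trees of growing boxes
\cite{Pem91}.

\begin{cor}\label{c.usf}
The uniform spanning forest of $\Z^d$ is not a hidden Markov field.
\end{cor}

\begin{proof}
By conditional independence, the support of a Markov field is a Markov set. By
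compactness, the support of a hidden Markov field is then a Markov image. In view
of Proposition~\ref{p.forest}, it is enough to show that each finite path is
contained in the uniform spanning forest with positive probability.

We use Kirchhoff's formula (see \cite{BLPS01}): an edge belongs to the uniform
spanning tree of a finite connected multigraph with probability equal to the
effective resistance between its ends. This resistance is at least the inverse of
the degree of either end. Conditioning on the presence of the first $k-1$ edges of
the path amounts to contracting them to a vertex of degree at most $2dk$. Hence,
in any box that contains it, a path with $\ell$ edges is present with probability
at least $\prod_{k=1}^{\ell}(2dk)^{-1}$. This bound passes to the limit.
\end{proof}

\section{Conclusion and future work}

From dimension three on, the blank cells are of no help in checking the sizes of
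clusters. By Theorem~\ref{t.size}, whenever $X_S$ is sofic, it is so by means of
flows carried by the clusters themselves. It would be interesting to know for
which other properties of clusters this remains true, for instance among the
properties of the abstract graphs that they induce.

Our negative results use only the Markov property. They therefore also apply to
local rules that vary arbitrarily from cell to cell, as long as the alphabet and
the range are fixed.

Finally, Proposition~\ref{p.sand} concerns one particular cover of the algebraic
actions of \cite{SV09}. It does not exclude that these actions have other covers
of equal entropy that are sofic, or of finite type.

\begin{thebibliography}{CHMMP14}

\bibitem[BLPS01]{BLPS01}
I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm.
Uniform spanning forests.
\emph{Ann. Probab.} 29 (2001), 1--65.

\bibitem[CHMMP14]{CHMMP14}
N.~Chandgotia, G.~Han, B.~Marcus, T.~Meyerovitch and R.~Pavlov.
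One-dimensional Markov random fields, Markov chains and topological Markov
fields.
\emph{Proc. Amer. Math. Soc.} 142 (2014), 227--242.

\bibitem[Dha90]{Dha90}
D.~Dhar.
Self-organized critical state of sandpile automaton models.
\emph{Phys. Rev. Lett.} 64 (1990), 1613--1616.

\bibitem[ES97]{ES97}
M.~Einsiedler and K.~Schmidt.
Markov partitions and homoclinic points of algebraic $\Z^d$-actions.
\emph{Proc. Steklov Inst. Math.} 216 (1997), 259--279.

\bibitem[Fag75]{Fag75}
R.~Fagin.
Monadic generalized spectra.
\emph{Z. Math. Logik Grundlagen Math.} 21 (1975), 89--96.

\bibitem[GR92]{GR92}
D.~Giammarresi and A.~Restivo.
Recognizable picture languages.
\emph{Int. J. Pattern Recognit. Artif. Intell.} 6 (1992), 241--256.

\bibitem[GRST96]{GRST96}
D.~Giammarresi, A.~Restivo, S.~Seibert and W.~Thomas.
Monadic second-order logic over rectangular pictures and recognizability by
tiling systems.
\emph{Inform. and Comput.} 125 (1996), 32--45.

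\bibitem[KM01]{KM01}
J.~Kari and C.~Moore.
New results on alternating and non-deterministic two-dimensional finite-state
automata.
In \emph{STACS 2001}, LNCS 2010, 396--406.

\bibitem[Nak92]{Nak92}
A.~Nakamura.
Three-dimensional connected pictures are not recognizable by finite-state
acceptors.
\emph{Inform. Sci.} 66 (1992), 225--234.

\bibitem[Pem91]{Pem91}
R.~Pemantle.
Choosing a spanning tree for the integer lattice uniformly.
\emph{Ann. Probab.} 19 (1991), 1559--1574.

\bibitem[Rei98]{Rei98}
K.~Reinhardt.
On some recognizable picture-languages.
In \emph{MFCS 1998}, LNCS 1450, 760--770.

\bibitem[RS95]{RS95}
R.~Raz and B.~Spieker.
On the ``log rank''-conjecture in communication complexity.
\emph{Combinatorica} 15 (1995), 567--588.

\bibitem[Sch96]{Sch96}
T.~Schwentick.
On winning Ehrenfeucht games and monadic NP.
\emph{Ann. Pure Appl. Logic} 79 (1996), 61--92.

\bibitem[SV09]{SV09}
K.~Schmidt and E.~Verbitskiy.
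Abelian sandpiles and the harmonic model.
\emph{Comm. Math. Phys.} 292 (2009), 721--759.

\end{thebibliography}
\end{document}
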